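\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{main}{Quasitriviality Theorem}
\newcommand{\p}{\partial}
\newcommand{\ve}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\sR}{\mathsf R}
\newcommand{\sC}{\mathsf C}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{On quasitriviality and integrability of perturbations of hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
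\maketitle

\begin{abstract}
Dubrovin, Liu and Zhang proved that semisimple bihamiltonian perturbations of hyperbolic systems are quasitrivial. We show that no Poisson bracket is needed: a single commuting flow in general position suffices, and the order of the reducing transformation obeys a sharp bound. In particular, all integrable perturbations of semi-Hamiltonian systems are quasitrivial. We prove the converse, to all orders, when the leading term has no Darboux integrals, and show that for genuinely nonlinear systems it fails in every other case. We also construct nontrivial integrable perturbations of an arbitrary semi-Hamiltonian system.
\end{abstract}

\tableofcontents

\section{Introduction}

Long wave expansions in one space dimension lead to systems
\begin{equation}\label{flow}
w^i_t=\sum_j V^i_j(w)w^j_x+\sum_{k\ge1}\ve^kX^i_k(w;w_x,w_{xx},\dots),\qquad i=1,\dots,n.
\end{equation}
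Here $X_k$ is homogeneous of degree $k+1$, the $s$-th derivative $w^{i,s}$ having degree $s$. We call such a system a \emph{flow} and denote it by $X$. It is \emph{polynomial} if the $X_k$ are polynomials in the derivatives with smooth coefficients. We are interested in perturbations of \emph{strictly hyperbolic} systems, for which $V$ has real distinct eigenvalues $\lm^1,\dots,\lm^n$. All series in $\ve$ are formal, and all statements are local in the dependent variables.

A perturbation is called quasitrivial if it can be removed by a substitution in which the derivatives may appear in denominators \cite{DZ}. Dubrovin, Liu and Zhang \cite{DLZ} proved that semisimple bihamiltonian perturbations have this property, and that the $\ve^k$ term of the substitution involves at most $[3k/2]$ derivatives. Their Problem~2 asks for wider classes, and proposes the perturbations of semi-Hamiltonian systems.

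For $n=1$ the answer is known. Liu and Zhang \cite{LZ} proved that every perturbation with $\lm'\ne0$ is quasitrivial if $\log u_x$ is allowed. Liu, Wu and Zhang \cite{LWZ} showed that the same substitution reduces the Hamiltonian structures, and asked for a version with several components. Dubrovin \cite{Du} raised the question for general Hamiltonian perturbations. For $n\ge2$ the closest result known to us is due to Yang \cite{Ya}: a Hamiltonian perturbation of an integrable genuinely nonlinear system is quasitrivial modulo $\ve^3$ if and only if it is integrable modulo $\ve^3$. Here we treat all $n$ and all orders, with no Hamiltonian assumption.

Suppose that $v_s=V'(v)v_x$ commutes with the strictly hyperbolic system $v_t=V(v)v_x$. Then $VV'=V'V$, so the eigenvectors $r_i$ of $V$ satisfy $V'r_i=\mu^ir_i$. Introduce the plane vectors
\begin{equation}\label{e}
P_i=(\lm^i,\mu^i),\qquad e_{ii}=r_i(P_i),\qquad e_{ij}=P_j-P_i\quad(j\ne i),
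\end{equation}
where $r_i(P_i)$ is the derivative along $r_i$. We write $e\wedge e'$ for the determinant of two plane vectors.

\begin{dfn}
The two systems form a \emph{nondegenerate pair} if, at every point and for every $i$, the vectors $e_{i1},\dots,e_{in}$ are nonzero and pairwise nonparallel.
\end{dfn}

The next lemma is of a familiar kind (cf.\ \cite{Ts,Se}).

\begin{lem}\label{diag}
For a nondegenerate pair there are local coordinates $u^1,\dots,u^n$ in which the systems read $u^i_t=\lm^iu^i_x$ and $u^i_s=\mu^iu^i_x$. Both $\lm$ and $\mu$ solve the linear system
\begin{equation}\label{ts}
\p_j\nu^i=a_{ij}(\nu^j-\nu^i),\quad i\ne j,\qquad a_{ij}:=\frac{\p_j\lm^i}{\lm^j-\lm^i},\quad \p_j=\frac{\p}{\p u^j},
\end{equation}
and for distinct $i,j,k$
\begin{equation}\label{sh}
R_{ijk}:=\p_ka_{ij}+a_{ij}a_{ik}-a_{ij}a_{jk}-a_{ik}a_{kj}=0.
\end{equation}
\end{lem}

A strictly hyperbolic diagonal system satisfying \eqref{sh} is called \emph{semi-Hamiltonian} \cite{Ts}. Each solution $\nu$ of \eqref{ts} gives a symmetry $D_\nu$: $u^i_\tau=\nu^iu^i_x$, and these symmetries commute. A polynomial perturbation of $D_\lm$ is \emph{integrable} if every $D_\nu$ is the leading term of a polynomial flow commuting with it. The system is \emph{genuinely nonlinear} if the $\p_i\lm^i$ vanish nowhere.

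We work on a box $B$, a product of intervals in the coordinates $u^i$. Put $p_i=u^i_x$ and
\[
\cP=C^\infty(B)[u^{i,s}:s\ge1],\quad \cA=\cP[p_1^{-1},\dots,p_n^{-1}],\quad \cR=\cA[\log p_1,\dots,\log p_n],
\]
with $\deg\log p_i=0$.

\begin{dfn}\label{qm}
A \emph{quasi-Miura transformation} is a substitution
\begin{equation}\label{tr}
w^i=u^i+\sum_{k\ge1}\ve^kF^i_k,\qquad F^i_k\in\cR,\quad\deg F^i_k=k.
\end{equation}
It is of \emph{Miura type} if all $F_k^i\in\cP$. It \emph{reduces} a flow if it carries the leading term of the flow into the flow itself. A flow that can be reduced is called \emph{quasitrivial} (trivial perturbations are included).
\end{dfn}

Our main result is the following.

\begin{main}
Let $X,X'$ be commuting flows with coefficients in $\cR$ whose leading terms form a nondegenerate pair.

i) There is a quasi-Miura transformation reducing both flows. It is unique up to composition with $\exp(\ve D_\nu)$, where $\nu$ solves \eqref{ts}.

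ii) Suppose the flows are polynomial and $X_k=X'_k=0$ for $1\le k<r$. Then the transformation can be chosen so that $F_k$ involves only derivatives of order at most
\begin{equation}\label{bound}
k+[k/r].
\end{equation}
If $r\ge2$, it can in addition be chosen with coefficients in $\cA$.
\end{main}

The bound \eqref{bound} is sharp for every $r$, and for $n\ge 2$ the second flow cannot be dispensed with (Section~\ref{ex}). For $n=1$ one may take for $X'$ the translation $w_s=w_x$, which gives the theorem of \cite{LZ}. The first corollary answers Problem~2 of \cite{DLZ}.

\begin{cor}\label{crit}
A perturbation of a semi-Hamiltonian system is quasitrivial if and only if it commutes with a flow with coefficients in $\cR$ such that the leading terms form a nondegenerate pair. Every integrable perturbation is quasitrivial.
\end{cor}

The second corollary contains the theorem of \cite{DLZ}.

\begin{cor}\label{ham}
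The transformation of the theorem reduces to its leading term every flow commuting with $X$ and $X'$, and every local Poisson bracket preserved by $X$ and $X'$. Every semisimple bihamiltonian structure is, after a Miura-type transformation, preserved by two flows satisfying the hypotheses of the theorem with $r=2$.
\end{cor}

Does quasitriviality in turn imply integrability? The answer depends on a classical property of the linear system \eqref{ts}.

\begin{dfn}
A \emph{Darboux integral} in the direction $j$ is a nonzero expression $g(\nu)=\sum_{s=0}^Sg_s(u)\,\p_j^s\nu^j$ which depends only on $u^j$ for every solution $\nu$ of \eqref{ts}.
\end{dfn}

For instance, $\nu^j$ is a Darboux integral if $\lm^j$ depends only on $u^j$. This always happens for $n=1$. The equations of gas dynamics with a generic adiabatic exponent have no Darboux integrals.

\begin{thm}\label{equiv}
Consider polynomial perturbations of a semi-Hamiltonian system.

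i) If there is no Darboux integral on any box, the following properties of a perturbation are equivalent:
\begin{itemize}
\item[(a)] it is integrable;
\item[(b)] it commutes with one polynomial flow, the leading terms forming a nondegenerate pair;
\item[(c)] it is quasitrivial.
\end{itemize}

ii) Suppose the system is genuinely nonlinear and has a Darboux integral. Fix finitely many of its symmetries $D_\nu$. Then on some box there is a quasitrivial perturbation to which these symmetries extend polynomially, but which is not integrable.
\end{thm}

In case i), for analytic systems, allowing arbitrary rational $F_k$ produces no further denominators (Proposition~\ref{den}).

Integrable perturbations are known to exist for semisimple bihamiltonian systems \cite{CPS} and for the hierarchies of semisimple flat F-manifolds \cite{ABLR}. The construction behind part ii) shows that no such additional structure is required.

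\begin{thm}\label{exist}
Every semi-Hamiltonian system has an integrable perturbation whose hierarchy of commuting flows cannot be reduced by a Miura-type transformation.
\end{thm}

Section~\ref{basic} proves Lemma~\ref{diag} and introduces coordinates on the jet space adapted to the hodograph method. For $n=1$ these coordinates, and the use of their negative degree, go back to \cite{LZ,LWZ}. Section~\ref{proof} proves the main theorem and Corollary~\ref{crit} by a filtration argument, in the spirit of the spectral sequences of \cite{CPS}. Section~\ref{pb} proves Corollary~\ref{ham}. Sections~\ref{int} and~\ref{fold} prove Theorems~\ref{equiv} and~\ref{exist}. Examples and open problems are collected in Section~\ref{ex}, and the Appendix recalls a formal solution of \eqref{ts}.

\section{Symmetries and hodograph coordinates}\label{basic}

\begin{proof}[Proof of Lemma \ref{diag}]
Let $\theta^i$ be the coframe dual to $r_i$, with $d\theta^i=\sum_{j<k}c^i_{jk}\theta^j\wedge\theta^k$. On a formal common solution $v(x,t,s)$ write $v_x=\sum p_ir_i$. Then $\theta^i$ pulls back to $p_i(dx+\lm^idt+\mu^ids)$. Computing the pullback of $\theta^i\wedge d\theta^i$ in two ways gives
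\[
\sum_{j<k,\ j,k\ne i}c^i_{jk}\,(e_{ij}\wedge e_{ik})\,p_ip_jp_k=p_i^2\sum_{j\ne i}\bigl(e_{ij}\wedge r_j(P_i)\bigr)p_j .
\]
The initial values of the $p_j$ are arbitrary. Hence $c^i_{jk}=0$ for $j,k\ne i$, and the Frobenius theorem provides the coordinates $u^i$. Also $r_j(P_i)$ is parallel to $e_{ij}$, which is \eqref{ts} for $\mu$. Finally, $\p_k\p_jP_i=\p_j\p_kP_i$ reads $R_{ijk}e_{ij}=R_{ikj}e_{ik}$, and \eqref{sh} follows.
\end{proof}

From now on \eqref{sh} is assumed and $r_i=\p_i$. Since $\p_ka_{ij}=\p_ja_{ik}$, there are positive functions $H_i$ with $a_{ij}=\p_j\log H_i$. By \eqref{sh}, for any vector function $y(u)$ the quantities
\begin{equation}\label{h}
h_{ij}=\p_jy^i+a_{ij}(y^i-y^j),\qquad i\ne j,
\end{equation}
satisfy, for distinct $i,j,k$,
\begin{equation}\label{comp}
\p_jh_{ik}+a_{ij}(h_{ik}-h_{jk})=\p_kh_{ij}+a_{ik}(h_{ij}-h_{kj}).
\end{equation}
We use the linear case of \emph{Darboux's existence theorem} (\cite[Livre III, Ch.~I]{Da}; see also \cite{Ts,BJK}). It says that, for smooth $h_{ij}$ satisfying \eqref{comp}, the system \eqref{h} has a smooth solution on the box with each $y^i$ prescribed arbitrarily on the $u^i$-line through a given point. In particular, finitely many of the derivatives
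\[
\nu_{j,s}:=\p_j^s\nu^j,\qquad s\ge0,
\]
of a solution of \eqref{ts} can be given arbitrary values at a point. All other derivatives are linear combinations of these. Indeed, differentiating \eqref{ts} gives, for $k\ne j$ and $s\ge1$,
\begin{equation}\label{b}
\p_k\nu_{j,s}=\sum_{r=1}^sb^{jk}_{s,r}\,\nu_{j,r}+b^{jk}_{s,0}\,(\nu^k-\nu^j),\qquad b^{jk}_{s,s}=-a_{jk},
\end{equation}
with coefficients independent of $\nu$.

A vector field $Y=(Y^1,\dots,Y^n)\in\cR^n$ is identified with the derivation $\sum\p_x^sY^i\,\p/\p u^{i,s}$. Put $\xi^i_\nu=D_\nu-\nu^i\p_x$. Then
\begin{gather}
[D_\nu,Y]^i=\xi^i_\nu Y^i-p_i\sum_k\p_k\nu^i\,Y^k,\label{br}\\
\xi^i_\nu u^i=0,\qquad\xi^i_\nu p_i=p_i\,\p_x\nu^i,\qquad \xi^i_\nu\log H_i=\p_x\nu^i-p_i\,\p_i\nu^i.\label{xi}
\end{gather}
By Taylor expansion, \eqref{tr} defines an automorphism $\Phi:f\mapsto f(w)$ of $\cR[[\ve]]$ commuting with $\p_x$. It reduces a flow $X=D_\lm+O(\ve)$ exactly when $\Phi X\Phi^{-1}=D_\lm$.

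Besides the degree we use the \emph{weight}. The variable $u^{i,s}$, $s\ge1$, has weight $s-1$; logarithms and functions of $u$ have weight $0$. Let $\wt f$ be the largest weight of a monomial of $f$, and put $|Y|=1+\max_i\wt Y^i$. Since $\p_x$ raises the weight by at most one,
\begin{equation}\label{wt}
\wt Y(f)\le\wt f+|Y|,\qquad |[Y,Z]|\le|Y|+|Z|.
\end{equation}

Define the \emph{hodograph coordinates} by
\[
z_{j,1}=\frac1{p_j},\qquad z_{j,s+1}=\frac1{p_j}\Bigl(\p_xz_{j,s}-\sum_{k\ne j}p_k\sum_{r=1}^sb^{jk}_{s,r}z_{j,r}\Bigr).
\]
By induction, $z_{j,s}\in\cP[p_j^{-1}]$ has degree $-1$ and weight $s-1$. For $s\ge2$ it equals $-p_j^{-s-1}u^{j,s}$ plus terms with derivatives of lower order. Therefore
\[
\cR=C^\infty(B)[z_{j,1}^{\pm1},\log z_{j,1},z_{j,2},z_{j,3},\dots],
\]
and giving $z_{j,s}$ the weight $s-1$ defines the same function $\wt$. In these coordinates put $\p_{j,s}=\p/\p z_{j,s}$ and
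\[
\nabla_k=\p_k+S_k+\sum_{j\ne k}\ \sum_{s\ge r\ge1}b^{jk}_{s,r}z_{j,r}\p_{j,s},\qquad S_k=\sum_{s\ge1}z_{k,s+1}\p_{k,s}.
\]

\begin{lem}\label{hod}
For every solution $\nu$ of \eqref{ts},
\begin{equation}\label{D}
D_\nu=\sum_k\nu^kp_k\nabla_k-\sum_k\sum_{s\ge1}\nu_{k,s}\p_{k,s}.
\end{equation}
If $Y^i=p_iy^i$, then $[D_\nu,Y]^i=p_i(L_\nu y)^i$, where
\begin{equation}\label{L}
(L_\nu y)^i=\sum_{k\ne i}(\nu^k-\nu^i)\,p_k\bigl(\nabla_ky^i+a_{ik}(y^i-y^k)\bigr)-\sum_k\sum_{s\ge1}\nu_{k,s}\p_{k,s}y^i .
\end{equation}
\end{lem}

\begin{proof}
We use Tsarev's generalized hodograph method \cite{Ts}. Let $W$ solve \eqref{ts}, with $W^j(u_0)=0$ and $W_{j,1}(u_0)\ne0$, and put $\widetilde W=W-t\nu$. The equations $\widetilde W^j(u)=x$ define $u(x,t)$ near the origin. Along this function $\p_k\widetilde W^j=0$ for $k\ne j$. Hence $\widetilde W_{j,1}u^j_x=1$ and $u^j_t=\nu^ju^j_x$. Differentiating in $x$ and using \eqref{b}, we find inductively that $z_{j,s}=\widetilde W_{j,s}(u)$. The $t$-derivative of this relation is \eqref{D} applied to $z_{j,s}$. Any finite jet with all $p_j\ne0$ arises from some $W$, so \eqref{D} is an identity. Formula \eqref{L} follows from \eqref{br}, \eqref{xi} and \eqref{D}, because $\p_x=D_1$.
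\end{proof}

\section{Proof of the Quasitriviality Theorem}\label{proof}

In this section monomials and gradings refer to the hodograph coordinates. The variables $z_{k,s}$ and $\log z_{k,1}$ are said to be of \emph{type} $k$. The \emph{$k$-degree} of a monomial is the degree of its factor of type $k$. We write $f_\om$ for the part of $f$ of weight $\om$.

Consider the algebra $\sR=\RR[z_1^{\pm1},\log z_1,z_2,\dots]$ of a single type, with the derivations $S=\sum z_{s+1}\p/\p z_s$ and $T=z_1^{-1}S$. It has two elementary properties.

\begin{itemize}
\item[(P1)] The operator $\p/\p z_1$ commutes with $S$, preserves the weight, and maps the part of degree $d$ onto the part of degree $d+1$. Its kernel $\RR[z_2,z_3,\dots]$ is zero in positive degrees and consists of constants in degree $0$.
\item[(P2)] Write $\sR=\RR\oplus\sR'$, where $\sR'$ is spanned by the nonconstant monomials. The operator $T$ raises the weight by one. It is injective on $\sR'$, as one sees from the highest variable present. Since weights are bounded below, $\sR'$ is a free $\RR[T]$-module.
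\end{itemize}
Both properties hold without the logarithm as well, provided surjectivity is claimed only for $d\ge1$. Fix a complement $\sC$ of $T\sR$ in $\sR'$, graded by degree and weight. It contains $z_1^{-1}$.

Let $\sR_j,\sR_j',\sC_j$ and $T_j=p_jS_j$ be the copies of type $j$. For each $i$,
\[
\cR=\bigoplus_{J\not\ni i}\cR^i_J,\qquad\cR^i_J=C^\infty(B)\otimes\sR_i\otimes\bigotimes_{j\in J}\sR'_j,\qquad J\subset\{1,\dots,n\}.
\]

Put $L=(L_\lm,L_\mu)$. For $c=(c',c'')$ with $c',c''\in\cR^n$, put $L\wedge c=L_\lm c''-L_\mu c'$. We regard the $i$-th component $c^i$ as a plane vector. Since $D_\lm$ and $D_\mu$ commute, $L\wedge Ly=0$. By \eqref{L},
\[
L=L^++L^0+(\text{terms lowering the weight}),\qquad L^0=\sum_kL^0_k,
\]
where
\begin{align}
(L^+y)^i&=\sum_{j\ne i}e_{ij}T_jy^i,\qquad\qquad (L^0_ky)^k=-e_{kk}\p_{k,1}y^k,\label{Lp}\\
(L^0_ky)^i&=e_{ik}\,p_k\bigl(\nabla^0_ky^i+a_{ik}(y^i-y^k)\bigr)-e_{kk}\p_{k,1}y^i\qquad(i\ne k),\label{L0}
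\end{align}
and $\nabla^0_k=\p_k-\sum_{j\ne k}a_{jk}\sum_sz_{j,s}\p_{j,s}$. The operator $L^+$ raises the weight by one. In the $i$-th component it preserves each $\cR^i_J$, and by (P2) its kernel is $\cR^i_\emptyset$. The operator $L^0_k$ preserves the weight, raises the $k$-degree by one, and preserves the other partial degrees. In particular:
\begin{equation}\label{obs}
\begin{gathered}
\text{if }y^j\in\cR^j_\emptyset\text{ for all }j\text{ and }\deg y\ge0,\\
\text{then the }\cR^i_\emptyset\text{-part of }(L^0y)^i\text{ is }-e_{ii}\p_{i,1}y^i .
\end{gathered}
\end{equation}

\begin{lem}\label{ker}
Let $y\in\cR^n$ be homogeneous of degree $d\ge0$. Assume that $Ly=0$ for a nondegenerate pair, or that $L_\lm y=0$ for a genuinely nonlinear system. If $d\ge1$, then $y=0$. If $d=0$, then $y$ is a solution of \eqref{ts}.

For a nondegenerate pair, a homogeneous $f\in\cR$ of positive degree with $\xi^i_\lm f=\xi^i_\mu f=0$ for some $i$ is zero.
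\end{lem}

\begin{proof}
Let $\om$ be the top weight of $y$. Then $L^+y_\om=0$, so $y^i_\om\in\cR^i_\emptyset$. Next, $L^0y_\om+L^+y_{\om-1}=0$, and \eqref{obs} gives $\p_{i,1}y^i_\om=0$. By (P1), a nonzero $y_\om$ must have $d=\om=0$ and depend on $u$ only. Then $Ly=0$ is \eqref{ts}.

We used only that no $e_{ij}$ vanishes. In the genuinely nonlinear case this is true of their first components. The operator $(\xi^i_\lm,\xi^i_\mu)$ is given by \eqref{L} without the terms $a_{ik}(y^i-y^k)$, and the same proof applies to it.
\end{proof}

The central step is the following vanishing theorem.

\begin{thm}\label{H1}
Let the pair be nondegenerate. Let $c$ be homogeneous of degree $d+1\ge1$, with $\wt c\le\om$ and $L\wedge c=0$. Then $c=Ly$ for some $y$ of degree $d$ with $\wt y\le\om$. If $d\ge1$ and $c$ has coefficients in $\cA$, then so has $y$.
\end{thm}

\begin{proof}
By induction on $\om$, it suffices to remove $c_\om$ by subtracting terms $Ly$ with $\wt y\le\om$. For the last assertion the same proof is carried out without logarithms.

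\emph{Step 1: normal form.} Subtract $Ly$, where $y^i\in\cR^i_\emptyset$ has weight $\om$. By \eqref{obs} and (P1) we can arrange that the $\cR^i_\emptyset$-part $\alpha^i$ of $c^i_\om$ is orthogonal to $e_{ii}$ in the Euclidean plane.

We have $L^+\wedge c_\om=0$, and this equation holds separately in each $\cR^i_J$. Let $t',t''$ be the two components of $\sum_{j\in J}e_{ij}T_j$. If $J$ contains two indices $j,k$, then $e_{ij}\wedge e_{ik}\ne0$. So $t',t''$ can replace $T_j,T_k$ as generators of the polynomial ring $C^\infty(B)[T_l:l\in J]$. The module $\cR^i_J$ is free over this ring. Hence $t'c''=t''c'$ implies $(c',c'')=(t'y,t''y)$, and this part of $c^i_\om$ is removed by an element $y$ of weight $\om-1$. If $J=\{j\}$, the equation says that the corresponding part of $c^i_\om$ is a multiple of $e_{ij}$, and we can reduce it modulo the image of $T_j$. These changes do not affect $\alpha^i$. We may thus assume
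\begin{equation}\label{nf}
c^i_\om=\alpha^i+\sum_{j\ne i}e_{ij}f^i_j,\qquad\alpha^i\perp e_{ii},\qquad f^i_j\in\cR^i_\emptyset\otimes\sC_j .
\end{equation}

Let $\pi^i$ be the projection of $\cR$ onto $\cR^i_\emptyset\otimes(\RR\oplus\bigoplus_{j\ne i}\sC_j)$ which annihilates all $T_j\cR^i_{\{j\}}$ and all $\cR^i_J$ with $|J|\ge2$. It preserves the partial degrees. The weight $\om$ part of $L\wedge c=0$ is $L^0\wedge c_\om+L^+\wedge c_{\om-1}=0$. Therefore
\begin{equation}\label{key}
\pi^i(L^0\wedge c_\om)^i=0,\qquad i=1,\dots,n.
\end{equation}

\emph{Step 2: the largest partial degree.} Suppose that all monomials of $c_\om$ have $k$-degree at most $m$, where $m\ge1$. Let a hat denote the part of $k$-degree $m$, and put $\hat c=\widehat{c_\om}$. The part of \eqref{key} of $k$-degree $m+1$ is $\pi^i(L^0_k\wedge\hat c)^i=0$.

For $i=k$ this reads $\p_{k,1}(e_{kk}\wedge\hat c^k)=0$, so $e_{kk}\wedge\hat c^k=0$ by (P1). The terms of \eqref{nf} lie in different direct summands. Since $\alpha^k\perp e_{kk}$ and $e_{kk}\wedge e_{kj}\ne0$, we get
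\begin{equation}\label{ck}
\hat c^k=0.
\end{equation}

For $i\ne k$ we have $\hat c^i=e_{ik}\hat f^i_k$. Write $\hat f^i_k=p_kF$, where $F$ has $k$-degree $m-1$. Substitute this in \eqref{L0}, using \eqref{ck} and the relations
\[
\p_ke_{ik}=e_{kk}-a_{ik}e_{ik},\qquad\p_{k,1}p_k=-p_k^2 .
\]
The result is
\[
(L^0_k\wedge\hat c)^i=(e_{ik}\wedge e_{kk})\bigl(p_k^2F+\p_{k,1}(p_kF)\bigr)=(e_{ik}\wedge e_{kk})\,p_k\,\p_{k,1}F .
\]
This element lies in $\cR^i_{\{k\}}$ and is annihilated by $\pi^i$. Also $e_{ik}\wedge e_{kk}=e_{kk}\wedge e_{ki}\ne0$. Hence $\p_{k,1}F=S_kG$ for some $G$ of $k$-degree $m$. By (P1), $G=\p_{k,1}G'$ with $G'$ of $k$-degree $m-1$, and
\begin{equation}\label{F}
\p_{k,1}(F-S_kG')=0 .
\end{equation}
If $m\ge2$, then $F=S_kG'$ by (P1). So $\hat f^i_k=T_kG'$, which by \eqref{nf} means $\hat f^i_k=0$. Thus $\hat c=0$ whenever $m\ge2$.

Consequently all partial degrees in $c_\om$ are at most $1$, and \eqref{ck} holds with $m=1$ for every $k$. A monomial of $c^i_\om$ therefore has $i$-degree at most $0$. It involves at most one other type, so its total degree is at most $1$. For $d\ge1$ this proves $c_\om=0$.

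\emph{Step 3: the case $d=0$.} Now $\alpha^i=0$ and $f^i_j=p_jF^i_j$, where all partial degrees of $F^i_j$ vanish. By \eqref{F} with $m=1$ and (P1), $f^i_j\in p_j\cR^i_\emptyset+T_j\cR$. Since $p_j\in\sC_j$, it follows that $F^i_j\in\cR^i_\emptyset$.

Take the part of \eqref{key} whose $i$-degree and $j$-degree equal $1$. The component $c^j_\om$ does not contribute, because $e_{ij}\wedge e_{ji}=0$. What remains is $(e_{ii}\wedge e_{ij})\,p_j\,\p_{i,1}F^i_j=0$. By (P1), $F^i_j=h_{ij}(u)$.

So $c_\om=0$ if $\om>0$. If $\om=0$, then $c^i=\sum_{j\ne i}e_{ij}p_jh_{ij}$. For distinct $i,j,k$ use $\nabla^0_jp_k=a_{kj}p_k$ and $\p_je_{ik}=a_{kj}e_{kj}-a_{ij}e_{ij}$. One finds that the coefficient of $p_jp_k$ in $(L^0_j\wedge c)^i$ is
\[
(e_{ij}\wedge e_{ik})\bigl(\p_jh_{ik}+a_{ij}(h_{ik}-h_{jk})\bigr).
\]
Adding the contribution of $L^0_k$, we see that $L\wedge c=0$ implies \eqref{comp}. Darboux's theorem gives a solution $y(u)$ of \eqref{h}, and $c=Ly$.
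\end{proof}

\begin{proof}[Proof of the Quasitriviality Theorem]
Suppose the terms of orders $\ve,\dots,\ve^{k-1}$ have been removed from both flows. Commutativity gives $[D_\lm,X'_k]=[D_\mu,X_k]$. Thus $c^i=p_i^{-1}(X^i_k,{X'}^i_k)$ has degree $k$ and satisfies $L\wedge c=0$. Theorem~\ref{H1} provides a vector field $Y_k$ of degree $k$ with
\[
X_k=[D_\lm,Y_k],\qquad X'_k=[D_\mu,Y_k],\qquad|Y_k|\le\max(|X_k|,|X'_k|).
\]
Conjugation by $\exp(\ve^kY_k)$ removes the terms of order $\ve^k$. The product $\Phi=\cdots\exp(\ve^2Y_2)\exp(\ve Y_1)$ reduces both flows.

The quotient of two reducing transformations commutes with $D_\lm$ and $D_\mu$, and so does its first nontrivial coefficient. By Lemma~\ref{ker} the coefficient of $\ve$ is some $D_\nu$. After multiplication by $\exp(-\ve D_\nu)$, the quotient is the identity by the same lemma. This proves i).

For ii) put $\sigma=1+1/r$ and take $Y_k=0$ for $k<r$. A polynomial of degree $l+1$ has weight at most $l$. So initially $|X_l|,|X'_l|\le\sigma l$ for all $l\ge1$. If these inequalities hold before the $k$-th step, then $|Y_k|\le\sigma k$. Because $\ad_{Y_k}D_\lm=-X_k$, the new coefficient of $\ve^l$ in $X$ is a linear combination of the fields $\ad_{Y_k}^mX_{l-mk}$ with $l-mk\ge k$, and similarly for $X'$. By \eqref{wt} the inequalities persist.

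Now $F^i_k$ is a linear combination of terms $Y_{k_1}\cdots Y_{k_m}(u^i)$ with $\sum k_a=k$. Hence $\wt F^i_k\le\sigma k-1$, which gives \eqref{bound}. If $r\ge2$, Theorem~\ref{H1} is used only with $d\ge1$, so no logarithms appear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crit}]
Choose a solution $\mu$ of \eqref{ts} with $\mu^i=(\lm^i)^2$ and generic values of $\p_i\mu^i$ at a given point. The pair $D_\lm,D_\mu$ is nondegenerate near that point. If $\Phi$ reduces $X$, then $\Phi^{-1}D_\mu\Phi$ is the required flow. If $X$ is integrable, such a flow exists by definition. The remaining implication is the theorem.
\end{proof}

\section{Reducing Hamiltonian structures}\label{pb}

A local Poisson bracket is given by an operator $\Pi=\sum_{k\ge0}\ve^k\Pi_k$. Here $\Pi_k$ is a matrix differential operator of degree $k+1$, with $\deg\p_x=1$. The argument below extends the one given for $n=1$ in \cite{LWZ}.

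\begin{proof}[Proof of Corollary \ref{ham}]
The statement about flows follows from Lemma~\ref{ker}. After the transformation, each coefficient $\Pi_k$ of an invariant bracket has entries over $\cR$ and satisfies
\[
D_\nu(\Pi_k)=\ell_\nu\Pi_k+\Pi_k\ell_\nu^\dagger,\qquad\ell_\nu^{ij}=\delta_{ij}\nu^i\p_x+p_i\,\p_j\nu^i,\qquad\nu=\lm,\mu .
\]
Suppose that $k\ge1$ and $\Pi_k=q\,\p_x^m+(\text{lower order terms})$ with $q\ne0$. The coefficient of $\p_x^{m+1}$ shows that $q$ is diagonal. The diagonal entries of the coefficient of $\p_x^m$ give
\[
\xi^i_\nu q^{ii}+\bigl((m+1)\p_x\nu^i-2p_i\,\p_i\nu^i\bigr)q^{ii}=0 .
\]
By \eqref{xi}, the function $H_i^2p_i^{m-1}q^{ii}$ is annihilated by $\xi^i_\lm$ and $\xi^i_\mu$. Its degree is $k$, so it vanishes by Lemma~\ref{ker}. Hence $\Pi_k=0$ for $k\ge1$.

Now let $(\Pi^{(1)},\Pi^{(2)})$ be a semisimple bihamiltonian structure, written in its canonical coordinates $u^i$ near a point $u_0$. Its terms linear in $\ve$ can be removed by a Miura-type transformation \cite[Theorem 3.1]{DLZ}. Let $\zeta\ne0$ be a constant different from the values of the $u^i$. The bracket $\Pi^{(2)}-\zeta\Pi^{(1)}$ has a nondegenerate leading metric, so it is Miura equivalent to its leading term \cite{Ge,DMS,DZ}. Hence each flat coordinate $f$ of that metric extends to a Casimir $C=\int(f+O(\ve^2))\,dx$. The flow $\Pi^{(1)}\delta C=\zeta^{-1}\Pi^{(2)}\delta C$ preserves both brackets. Flows with different $\zeta$ commute, since $\{C,C'\}_2=\zeta\{C,C'\}_1=\zeta'\{C,C'\}_1$.

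It remains to find a nondegenerate pair among their linear combinations. Let $H_i$ here be the Lam\'e coefficients of the first metric (they may be imaginary). Put $\gamma_{ki}=H_k^{-1}\p_kH_i$ and $\p_if=H_i\psi_i$. The vector $\psi(u_0)$ is arbitrary, and by \cite[Appendix]{DLZ}
\begin{gather*}
\p_i\psi_k=\gamma_{ki}\psi_i\quad(k\ne i),\qquad \chi_i:=\p_i\psi_i+\sum_{k\ne i}\gamma_{ki}\psi_k=-\frac{\rho_i}{u^i-\zeta},\\
\rho_i=\tfrac12\psi_i+\sum_{k\ne i}(u^k-u^i)\gamma_{ki}\psi_k .
\end{gather*}
The leading term of the flow is given by the covariant Hessian of $f$. It is diagonal, with velocities $\nu^i=\chi_i/H_i$. Differentiating, we get
\[
\p_i\chi_i=\frac32\,\frac{\rho_i}{(u^i-\zeta)^2}+\frac{\rho_i'}{u^i-\zeta}.
\]
Here $\rho_i\ne0$ and $\rho'_i$ are linear forms in $\psi$ independent of $\zeta$. The poles in $\zeta$ show that no nontrivial linear relation between the $\chi_i(u_0)$ and $\p_i\chi_i(u_0)$ can hold for all $\psi(u_0)$ and infinitely many $\zeta$. We can therefore choose $2n$ flows, with distinct $\zeta$, whose linear combinations realize arbitrary values of $\nu^i(u_0)$ and $\p_i\nu^i(u_0)$. Take two combinations with $P_i=(i,i^2)$ and $e_{ii}=(0,1)$ at $u_0$. They satisfy the hypotheses of the theorem with $r=2$.
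\end{proof}

\section{From quasitriviality to integrability}\label{int}

Let $\cM$ be the free $C^\infty(B)$-module on the symbols $\nu_{j,s}$, $s\ge0$. The derivatives $\p_k$ act on it by \eqref{ts} and \eqref{b}. Suppose $0\ne g\in\cM$ and $\p_lg=0$ for all $l\ne j$. Then $g$ contains no $\nu_{l,s}$ with $l\ne j$, for the highest such symbol would produce $\nu_{l,s+1}$ in $\p_lg$. So $g$ is a Darboux integral.

\begin{lem}\label{pole}
Suppose there is no Darboux integral on $B$. Let $Z$ be a homogeneous vector field with components in $\cR\otimes_{C^\infty(B)}\cM$. If $[D_\lm,Z]$ is polynomial in the derivatives, then so is $Z$.
\end{lem}

\begin{proof}
In this proof monomials, types and weights refer to the variables $u^{i,s}$ and $\log p_i$.

Consider the algebras $\mathsf S=\RR[p^{\pm1},\log p,p',p'',\dots]$ and $\mathsf P=\RR[p,p',\dots]$ with the derivation $T:p^{(s)}\mapsto p^{(s+1)}$. Suppose $Tf\in\mathsf P$, and let $p^{(s)}$ be the highest variable in $f$. Then $\p f/\p p^{(s)}$ is the coefficient of $p^{(s+1)}$ in $Tf$, so it lies in $\mathsf P$. Subtracting a polynomial from $f$ and repeating, we get $f\in\mathsf P$. Thus $T$ is injective on $\mathsf S/\mathsf P$. As in (P2), this quotient is a free $\RR[T]$-module. Hence $\mathsf S=\RR\oplus\mathsf P'\oplus\mathsf Q$, where $\mathsf P=\RR\oplus\mathsf P'$ and the modules $\mathsf P',\mathsf Q$ are free.

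The part of $\xi^i_\lm$ that raises the weight is $\xi^+=\sum_{l\ne i}(\lm^l-\lm^i)T_l$. Apply the above splitting in each type. It shows that the kernel of $\xi^+$ on $(\cR/\cP)\otimes\cM$ consists of the classes of elements involving only type $i$.

Discard the polynomial monomials of $Z$. Suppose that something remains, of top weight $\om$. By \eqref{br}, $\xi^+Z^i_\om$ is polynomial, so each $Z^i_\om$ involves only type $i$. Choose $i$ with $Z^i_\om\ne0$. Let $\sigma$ be a monomial of $Z^i_\om$ with the highest power of $\log p_i$, and let $g\in\cM$ be its coefficient.

For $l\ne i$ we compute the coefficient of the nonpolynomial monomial $p_l\sigma$ in \eqref{br}. The term $\xi^+Z^i_{\om-1}$ does not contribute, since its monomials have positive weight in a type other than $i$. The terms $p_i\p_k\lm^iZ^k_\om$ do not contribute either: for $k=i$ they contain no $p_l$, and for $k\ne i$ they are polynomial in type $i$. There remains $\xi^i_\lm Z^i_\om$. The only term of weight $s-1$ containing $p_l$ in
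\[
\xi^i_\lm u^{i,s}=\sum_{r=1}^s\binom sr(\p_x^r\lm^i)\,u^{i,s+1-r}
\]
is $s\,\p_l\lm^i\,p_l\,u^{i,s}$. With $d=\deg Z$, and by the choice of $\sigma$, the coefficient is therefore
\[
(\lm^l-\lm^i)(\p_lg+d\,a_{il}\,g).
\]
It must vanish for all $l\ne i$. So $H_i^dg$ is a Darboux integral, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv} i)]
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) were obtained in Section~\ref{proof}. Let $\Phi$ reduce $X$. The flows $X_\nu=\Phi^{-1}D_\nu\Phi$ commute with each other and with $X$. Their coefficients $X_{\nu,k}$ are linear in $\nu$ and its derivatives, so they have components in $\cR\otimes\cM$. If $X_{\nu,l}$ is polynomial for $l<k$, then
\[
[D_\lm,X_{\nu,k}]=-\sum_{l=1}^k[X_l,X_{\nu,k-l}]
\]
is polynomial. By Lemma~\ref{pole}, so is $X_{\nu,k}$. Hence $X$ is integrable.
\end{proof}

The definition of quasitriviality in \cite{DLZ} admits arbitrary rational functions of the derivatives. In the present situation this gives no new denominators.

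\begin{prp}\label{den}
Let $X$ be a polynomial perturbation, with analytic coefficients, of a semi-Hamiltonian system with no Darboux integral on any box. Suppose it is reduced by a substitution \eqref{tr} in which the $F_k$ are homogeneous rational functions of the derivatives over the field $\mathbb K$ of meromorphic functions on $B$. Then the denominators of the $F_k$ are monomials in $p_1,\dots,p_n$.
\end{prp}

\begin{proof}
Let $k$ be the first index for which this fails. Then $[D_\lm,F_k]$ has only monomial denominators. Let $Q\in\mathbb K[z_{j,s}]$ be an irreducible homogeneous factor of a denominator of $F_k$, other than the $z_{j,1}$. Let $F^i_k$ be a component with a pole of maximal order along $Q$. By \eqref{br}, $Q$ divides $\xi^i_\lm Q$.

Suppose $z_{l,s}$ is the highest variable of a type $l\ne i$ in $Q$. By \eqref{D}, the coefficient of $z_{l,s+1}$ shows that $Q$ divides $\p_{l,s}Q$, which is impossible. So $Q$ involves only type $i$. Separating the coefficients of the $p_l$, we get
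\[
\nabla_lQ\in\mathbb K\,Q\quad(l\ne i),\qquad\sum_s\lm_{i,s}\p_{i,s}Q=0 .
\]
Consider the $\mathbb K$-span of the linear forms that are iterated derivatives of $Q$ in the $z_{i,s}$. It is stable under $\nabla_l$, $l\ne i$. Take in it an element $G=\sum_{s=1}^Sg_sz_{i,s}$ with $S$ minimal and $g_S=H_i$. Then $\nabla_lG$ does not contain $z_{i,S}$, so it vanishes. By \eqref{b}, the expression $g(\nu)=\sum g_s\nu_{i,s}$ satisfies $\p_lg(\nu)=\phi_l\,(\nu^l-\nu^i)$ for some $\phi_l\in\mathbb K$. The second equation above gives $g(\lm)=0$, and therefore $\phi_l=0$. So $g$ is a Darboux integral on some box, a contradiction.
\end{proof}

\section{Construction of quasitrivial perturbations}\label{fold}

Fix an index $j$, and write $p=u^j_x$, $q=u^j_{xx}$. The idea is to deform the hodograph data by a solution of \eqref{ts} that is singular at a critical value of $u^j$, and then to cancel the resulting poles by a quasi-Miura transformation.

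Let $K$ be the algebra over $C^\infty(B)$ generated by $q^{-1}$ and all derivatives $u^{i,s}$ except $p$. Put $\cO=K[[p]]$ and $\cF=K((p))$. The derivations $\p_x$ and $D_\nu$ act on $\cF$ and preserve $\cO$. By \eqref{xi}, $\xi^j_\nu$ preserves $p\,\cO$. Let $\cC$ be the kernel of $\p_x$ in $\cO$. Since $\p_xp=q$ is invertible, $\cC\cap p\,\cO=0$. The formula
\[
f^*=\sum_{m\ge0}\frac{(-p)^m}{m!}(q^{-1}\p_x)^mf
\]
defines a ring homomorphism $\cO\to\cC$ with $f^*\equiv f\bmod p$. It is evaluation at the nearby critical point of $u^j(x)$. The derivation $D_\nu$ preserves $\cC$ and coincides there with $\xi^j_\nu$. Hence $D_\nu f^*=(\xi^j_\nu f)^*$.

We have $\xi^j_\nu q\equiv2q\,\p_x\nu^j\bmod p$. Together with \eqref{xi}, this shows that $(u^j)^*$ and $A=(H_j^{-2}q)^*$ are annihilated by all $D_\nu$. Since $u^j-(u^j)^*=p^2/(2q)+O(p^3)$, we can define
\[
\eta=\sqrt{2A\,(u^j-(u^j)^*)}=p/H_j+O(p^2)\in\cO .
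\]
Then $\deg A=2$, $\deg\eta=1$, and $D_\nu\eta=A\eta^{-1}D_\nu u^j$.

For a monomial, let $N$ be the sum of the exponents of the variables $u^{j,s}$, $s\ge1$. For $f\in\cF$, let $N(f)$ be the infimum over its monomials. Neither $\p_x$ nor $f\mapsto f^*$ lowers $N$, and $N(u^j-(u^j)^*)\ge1$. It follows that $N(A^a)\ge a$ and $N(\eta^a)\ge a$ for all integers $a$.

\begin{lem}\label{constr}
Let $k\ge2$, and let $I\in\cC$ be nonzero and homogeneous of degree $k+2$, with $N(I)\ge4+k/3$. There is a quasi-Miura transformation $\Phi$, not of Miura type, such that $X_\nu=\Phi^{-1}D_\nu\Phi$ is polynomial if and only if $D_\nu I=0$.
\end{lem}

\begin{proof}
Take the vector functions $\vartheta_m(u)$ of the Appendix and put
\[
\Theta=\sum_{m\ge0}\kappa_m\vartheta_m(u)A^{-m}\eta^{2m-3},\qquad\kappa_0=1,\quad\kappa_{m+1}=\frac{\kappa_m}{2m-1},\qquad\theta=I\Theta .
\]
Differentiate $\theta$ formally in $u$, treating $I$ and $A$ as constants and setting $\p_l\eta=\delta_{lj}A/\eta$. By Lemma~\ref{wave}, $\theta$ satisfies \eqref{ts}. Its derivatives $\p^\alpha\theta$ converge in $\cF$, have degree $k-1$, and satisfy $N(\p^\alpha\theta)\ge1+k/3-|\alpha|$. The derivation $\p_x$ acts on them by the chain rule, and so does $D_\nu$ if $D_\nu I=0$.

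\emph{A singular solution.} For a solution $\chi$ of \eqref{ts} and $m\ge1$, the expression $D_\chi^mu^i$ is a sum of products of a differential polynomial with $m$ factors $\p^\alpha\chi^l$. These factors carry at most $m-1$ derivatives in total. Let $\tilde u\in\cF[[\ve]]^n$ be the result of substituting $\theta$ for $\chi$ in $\exp(\ve^kD_\chi)u$.

Call a series in $\ve\cF[[\ve]]$ \emph{admissible} if its $\ve^l$ coefficient has degree $l$ and $N\ge1+l/3$. The above count shows that $\tilde u-u$ is admissible. Moreover,
\begin{equation}\label{sol}
D_\nu\tilde u^i=\nu^i(\tilde u)\,\p_x\tilde u^i\qquad\text{if }D_\nu I=0 .
\end{equation}
Indeed, this holds for $\exp(\ve^kD_\chi)u$, because $D_\chi$ and $D_\nu$ commute. After mixed derivatives are eliminated by \eqref{ts}, it becomes in each order a polynomial identity in the $\chi_{l,s}$, whose values at a point are arbitrary. So it remains true for $\theta$.

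\emph{Cancelling the poles.} We construct an admissible series $\sum\ve^lF_l$, with $F^i_l\in\cP[p^{-1}]$, such that
\[
\tilde w:=\tilde u+\sum_l\ve^lF_l(\tilde u)\in\cO[[\ve]]^n .
\]
Suppose $F_1,\dots,F_{l-1}$ have been found. Differentiation in a jet variable lowers $N$ by at most one. By Taylor's formula, $\tilde u-u+\sum_{l'<l}\ve^{l'}F_{l'}(\tilde u)$ is therefore admissible. Let $-F_l$ be the part of its $\ve^l$ coefficient with negative powers of $p$. If a monomial of $F_l$ contains $p^aq^b$, then
\[
2a+b\ge3N-\deg\ge3 .
\]
Since $a<0$, we get $b>0$. Thus $F_l$ has no negative powers of $q$, as required.

Let $\Phi$ be the transformation \eqref{tr} with these coefficients. Its first nonzero coefficient $F_k$ is minus the polar part of the vector field $Y^i=I\Theta^ip_i$. Since $Y^j=IH_j^2p^{-2}+O(p^{-1})$, it is not of Miura type.

\emph{Polynomiality.} The coefficients of $X_\nu$ lie in $\cP[p^{-1}]$, and $D_\nu w=X_\nu(w)$. If $D_\nu I=0$, then \eqref{sol} allows us to substitute $\tilde u$ for $u$, so $D_\nu\tilde w=X_\nu(\tilde w)$. The left side has coefficients in $\cO$. If $X_{\nu,l'}$ is polynomial for $l'<l$, the coefficient of $\ve^l$ shows that the components of $X_{\nu,l}$ lie in $\cO\cap\cP[p^{-1}]=\cP$. So $X_\nu$ is polynomial.

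In general $X_{\nu,k}=[D_\nu,F_k]\equiv-[D_\nu,Y]$ modulo $\cO$, the bracket being defined by \eqref{br}. As $\Theta$ satisfies \eqref{ts}, we have $[D_\nu,Y]^i=(D_\nu I)\,\Theta^ip_i$. If $D_\nu I\ne0$, the $j$-th component has a double pole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Apply Lemma~\ref{constr} with $I=A^{10}$ and $k=18$. All the flows $X_\nu$ are polynomial, and they commute. By the uniqueness in the Quasitriviality Theorem, any transformation reducing all of them differs from $\Phi$ locally by a factor $\exp(\ve D_\nu)$. So it is not of Miura type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv} ii)]
Let $g$ be a Darboux integral in the direction $j$. If $g(\mu)\not\equiv0$ for a solution $\mu$, pass to a box where $g(\mu)$ does not vanish, and replace $g$ by $\p_j\circ g(\mu)^{-1}g$. This is again a Darboux integral. It annihilates $\mu$ and everything that $g$ annihilated. We may thus assume that $g$ annihilates $1$, $\lm$ and the given solutions.

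Since $g(1)=0$, we have $g(\nu)=\sum_{s\ge1}g_s\nu_{j,s}$. Put $G=\sum g_sz_{j,s}\in\cP[p^{-1}]$. By \eqref{b}, $\nabla_lG=0$ for $l\ne j$. So \eqref{D} gives
\begin{equation}\label{G}
\xi^j_\nu G=-g(\nu).
\end{equation}
There is a unique expansion $G=\sum_{m\ge m_0}G_m\eta^m$ with $G_m\in\cC$: take $G_{m_0}=(\eta^{-m_0}G)^*$, subtract, and repeat. The coefficient $G_0$ is reached in finitely many steps, so $N(G_0)>-\infty$. Its degree is $-1$. Since $\xi^j_\nu\eta=0$, the constant term of \eqref{G} is $D_\nu G_0=-g(\nu)^*$.

For large $M$, Lemma~\ref{constr} applies to $I=A^MG_0$ and $k=2M-3$. Then $X_\nu$ is polynomial exactly when $g(\nu)=0$. In particular $X_\lm$ is a polynomial quasitrivial perturbation, and the given symmetries extend to it. By Lemma~\ref{ker} and genuine nonlinearity, $X_\nu$ is the only flow with leading term $D_\nu$ that commutes with $X_\lm$. As $g(\nu)\ne0$ for some $\nu$, the perturbation is not integrable.
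\end{proof}

\section{Examples and concluding remarks}\label{ex}

\noindent\emph{Example 1. The bound \eqref{bound} is sharp.} Consider $w_t=ww_x+\ve^r\p_x^{r+1}w$ and a reducing transformation obeying \eqref{bound}. Put $f_m=\p F_{rm}/\p u^{(m(r+1))}$ and $f_0=1$. Differentiating the $\ve^{rm}$ coefficient of the equation with respect to $u^{(m(r+1))}$ gives
\[
(D_\lm-u\p_x)f_m+m(r+1)\,u_xf_m=f_{m-1}.
\]
Hence $f_m\ne0$ for all $m$, and the bound is attained whenever $r$ divides $k$.

\medskip
\noindent\emph{Example 2. A second flow is needed.} The system
\[
w^1_t=w^1w^1_x+\ve^2(w^2_x)^3,\qquad w^i_t=w^iw^i_x\quad(i\ge2),
\]
on a box where the $w^i$ are distinct, is not quasitrivial. Otherwise Lemma~\ref{ker} would allow us to assume $F_1=0$, and $y^i=F^i_2/p_i$ would solve $L_\lm y=(p_2^3/p_1,0,\dots,0)$. The right side has weight $0$ and no part in $\cR^i_\emptyset$. The proof of Lemma~\ref{ker} then gives $y=0$, which is absurd.

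\medskip
\noindent\emph{Example 3. Gas dynamics.} In Riemann invariants, the system
\[
v_t+(v^2/2+\rho^\kappa)_x=0,\qquad\rho_t+(\rho v)_x=0,\qquad\kappa>0,
\]
has $a_{ij}=\beta/(u^j-u^i)$ with $\beta=1/\kappa-1/2$. For $\beta\ne0$, \eqref{ts} is equivalent to the Euler--Poisson--Darboux equation
\[
(u^2-u^1)\,\p_1\p_2\nu^1+\beta\,\p_1\nu^1-(\beta+1)\,\p_2\nu^1=0 .
\]
Classically, a Darboux integral exists only if the Laplace sequence of this equation terminates, and this requires $\beta\in\mathbb Z$ \cite[Livre IV]{Da2}. For all other $\kappa$, including shallow water ($\kappa=1$), a polynomial perturbation is quasitrivial if and only if it is integrable.

\medskip
Two questions are not settled here.

\smallskip
\noindent\textbf{Problem 1.} Decide when quasitriviality implies integrability for systems that have a Darboux integral but are not genuinely nonlinear.

\smallskip
\noindent\textbf{Problem 2.} The perturbations of Theorem~\ref{exist} begin at a high power of $\ve$. Classify all integrable perturbations of a given semi-Hamiltonian system, in particular those beginning with a third order dispersion.

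\appendix
\section{Appendix: formal progressing waves}

We adapt the classical progressing wave expansion \cite{CL} to \eqref{ts}. Denote the right side of \eqref{h} by $h_{ij}(y)$, and fix $j$.

\begin{lem}\label{wave}
There are vector functions $\vartheta_0,\vartheta_1,\dots$ on $B$ with $\vartheta^i_0=\delta_{ij}/H_j$ and
\[
h_{il}(\vartheta_m)=0\quad(l\ne i,j),\qquad h_{ij}(\vartheta_m)=-\vartheta^i_{m+1}\quad(i\ne j).
\]
Consequently $\sum_m\vartheta_m\phi_m(u^j)$ formally solves \eqref{ts} whenever $\phi'_{m+1}=\phi_m$.
\end{lem}

\begin{proof}
The first family of equations holds for $\vartheta_0$. Suppose it holds for $\vartheta_m$, and define $\vartheta^i_{m+1}$, $i\ne j$, by the second family. Identity \eqref{comp} for $y=\vartheta_m$ gives $h_{il}(\vartheta_{m+1})=0$ for $i,l\ne j$. The remaining equations are
\[
\p_l(H_j\vartheta^j_{m+1})=H_ja_{jl}\vartheta^l_{m+1},\qquad l\ne j.
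\]
Their compatibility is \eqref{comp} with first index $j$, for the vector with $y^j=0$ and $y^l=\vartheta^l_{m+1}$. So $\vartheta^j_{m+1}$ is found by a quadrature. The last assertion follows by collecting the coefficients of each $\phi_m$.
\end{proof}

\end{document}
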